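\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{^{\top}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\para}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\clip}{clip}

\title{Optimal Constructive Bounds for $\ell_2$ Prefix Discrepancy\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given vectors $v_1,\dots,v_n\in\R^d$ of Euclidean norm at most one, the $\ell_2$ prefix discrepancy problem asks for signs that keep every partial sum short. OpenAI \cite{OAI26} recently showed, by an existential argument, that the optimal bound is $\Theta(\sqrt d)$. Known efficient algorithms reach it only for short sequences. Dutta, Jha and Jiang \cite{DJJ26} need $d\ge\log^7n$, and Aden-Ali \cite{AA26} needs $d=\Omega(\log n)$.

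We remove the restriction. For all $n$ and $d$, we find signs with prefix discrepancy $O(\sqrt d)$ for the prescribed order, in expected time $O(nd)+n^{1+o(1)}$.

A linear feedback rule turns the problem into a game with small adversarial shifts, and a tree-partition splits this game into nearly orthogonal games on $\mathrm{polylog}(n)$ variables. In each of them, the part of large rank is played by sampling. The part of small rank is split once more and solved by exhaustive search.
\end{abstract}

\section{Introduction}

Steinitz \cite{Ste13} proved that a zero-sum family of vectors in the unit ball of a $d$-dimensional normed space can be ordered so that its partial sums have norm $O(d)$. For the Euclidean norm the lower bound is $\Omega(\sqrt d)$, and it was long conjectured to be the truth.

\para{Prefix Discrepancy.} In the harder signed problem the order is fixed, and one seeks $x\in\{\pm1\}^n$ minimizing $\max_t\|\sum_{j\le t}x_jv_j\|_2$. B\'ar\'any and Grinberg \cite{BG81} achieved $O(d)$ by an efficient algorithm. Banaszczyk \cite{Ban12} proved the bound $O(\sqrt d+\sqrt{\log n})$ non-constructively. On the algorithmic side, Bansal and Garg \cite{BG17} obtained $O(\sqrt{d\log n})$, and Dutta, Jha and Jiang \cite{DJJ26} obtained $O(\sqrt d+d^{1/4}\log^{7/4}n)$.

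Two results have appeared since. Aden-Ali \cite{AA26} gave a linear-time online algorithm that matches Banaszczyk's bound. OpenAI \cite{OAI26} proved that signs achieving $O(\sqrt d)$ always exist, and noted that the proof supplies no efficient algorithm. To our knowledge, the best published polynomial-time bound is therefore $O(\min\{d,\sqrt d+\sqrt{\log n}\})$. For $n\ge 2^{d^2}$ this is no better than the bound of \cite{BG81}.

\subsection{Our Results}

\begin{theorem}[Algorithmic $\ell_2$ to $\ell_2$ prefix discrepancy]\label{thm:main}
There is a randomized algorithm that, given $v_1,\dots,v_n\in\R^d$ with $\|v_j\|_2\le1$, always returns $x\in\{\pm1\}^n$ with
\[
\max_{t\in[n]}\Big\|\sum_{j\le t}x_jv_j\Big\|_2=O(\sqrt d).
\]
Its expected running time is $O(nd)+n\,2^{(\log\log n)^{O(1)}}=O(nd)+n^{1+o(1)}$.
\end{theorem}

Orthonormal vectors show that the bound is optimal up to the constant. The running time is almost linear in the input size. We count operations on real numbers, and charge $\mathrm{poly}(m)$ for the spectral decomposition of an $m\times m$ matrix.

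The other two results of \cite{DJJ26} also become optimal for all $n$ and $d$.

\begin{corollary}\label{cor:main}
In expected time $O(nd\log n)+n^{1+o(1)}$ one can
\begin{enumerate}
\item[(a)] order any zero-sum family with $\|v_j\|_2\le1$ so that all partial sums have $\ell_2$ norm $O(\sqrt d)$;
\item[(b)] sign any sequence with $\|v_j\|_\infty\le1$ so that all prefix sums have $\ell_2$ norm $O(d)$.
\end{enumerate}
\end{corollary}

\subsection{Our Approach in a Nutshell}

By \cite{AA26} we may assume $d\le\log n$. The difficulty is that a union bound over all prefixes costs $\sqrt{\log n}$. We write each prefix sum as a sum of nearly orthogonal contributions from small groups of variables. We then sign each group so that its contribution has squared norm at most a constant times its \emph{current rank}. The ranks add up to $O(d)$, and Pythagoras gives the theorem. Union bounds over the whole sequence are applied only to quantities so small that a $\mathrm{polylog}(n)$ loss is harmless.

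\para{Roadmap.} Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:framework} sets up the framework. Section~\ref{sec:basic} gives two basic strategies, which Section~\ref{sec:main} combines. The appendix supplies the existence argument behind the exhaustive search.

\subsection{Further Related Work}

\para{Feedback and Shifts.} Linear feedback drives the self-balancing walk of Alweiss, Liu and Sawhney \cite{ALS21}. Its use as a filter, together with signs that tolerate adaptive shifts, is taken from \cite{OAI26}.

\para{Signs from Densities.} Guo, Fang and Lu proved the Koml\'os conjecture using nearly shift-invariant densities, and later gave an algorithm for it \cite{GFL26}. Both concern the final sum only. Our Lemma~\ref{lem:KL} is a version of the shifted-sign proposition of \cite{OAI26}, proved by the splitting argument of Karingula and Lovett \cite{KL26}. The rest of the appendix follows the plan of \cite{OAI26}: weighted energies, dyadic spectral scales, a trace budget and Gaussian correlation. We need a bound in terms of the current numerical rank, with side constraints, so we give a separate and complete proof.

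\para{Other Tools.} Lemma~\ref{lem:part} adapts the tree-partitions of graphs of bounded degree and treewidth \cite{DO95,Woo09}. Writing a sign as a combination of coupled copies of one process, as we do in Lemma~\ref{lem:large}, is the idea of \cite{AA26}.

\section{Overview of Our Approach}\label{sec:overview}

\para{Feedback.} Write $x_t=m_t+\xi_t$, where $m_t$ is a small multiple of minus the inner product of $v_t$ with the current sum. The contribution of each $\xi_j$ then shrinks as later vectors arrive, and only $\mathrm{polylog}(n)$ variables matter at any time. The price is that $\xi_t$ must be chosen from $\{\pm1-m_t\}$, where $m_t$ depends on all earlier choices. We treat $m_t$ as adversarial. This lets each group play its own game, however the groups are interleaved.

\para{Groups.} Two variables interact if their contributions have a non-negligible inner product. This graph has small degree and small pathwidth. It can therefore be cut into small groups on $O(\log n)$ levels, such that different groups interact only across consecutive levels.

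\para{Large and Small Rank.} Inside a group a union bound costs $\mathrm{poly}(\log\log n)$, which is affordable whenever the rank is at least that large. The variables that matter at the remaining times form a much thinner instance. We partition it again, into cells of $\mathrm{poly}(\log\log n)$ variables, and search the game tree of each cell.

\para{Remainders.} Each group leaves a tiny remainder, and remainders could accumulate. We prevent this by asking each group to make one linear form nonpositive, namely the gradient of a potential function.

\section{Preliminaries and Our Framework}\label{sec:framework}

\para{Notation.} We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_F$ for the Frobenius norm. Logarithms have base $2$. The symbols $O(\cdot)$ and $\lesssim$ hide absolute constants. Except in Section~\ref{sec:together}, we assume that $d\le\log n$ and that $n$ exceeds a large constant. Put
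\[
\ell=\lceil\log\log n\rceil,\quad c=\ell^{-10},\quad(\theta_0,w_0)=(2^{-12\ell},2^{26\ell}),\quad(\theta_1,w_1)=(\ell^{-100},3\ell^{220}).
\]
A quantity is \emph{moderate} if it is $2^{O(\ell)}$. It is \emph{negligible} if we can make it at most $2^{-K\ell}$ for any desired constant $K$. ``With high probability'' means with probability at least $1-n^{-3}$.

\subsection{Systems and the Shifted Game}

A \emph{system} consists of contractions $C_1,\dots,C_T$ of $\R^d$, a set $J\subseteq[T]$ of \emph{variables}, and vectors $v_j$ of norm at most $1$ for $j\in J$. Put $r_{tj}=C_t\cdots C_{j+1}v_j$ for $t\ge j$, and $r_{tj}=0$ for $t<j$. Let $R_t$ be the matrix with columns $r_{tj}$. The system is \emph{damped} if $\|R_t\|^2\le1/c$ for all $t$. We may restrict a system to a subset $G$ of its variables, which we indicate by a subscript. We may also drop times that are not variables, by composing contractions.

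Fix a threshold $\theta$. At a time $t\ge j$, the variable $j$ is \emph{alive} if $\|r_{tj}\|\ge\theta$, and \emph{dead} otherwise. Write $R_t=Z_t+Y_t$, where $Z_t$ keeps the alive columns and $Y_t$ the dead ones. The \emph{span} of $j$ is $[j,p_j]$, where $p_j$ is the first time at which $j$ is dead, or $T$ if there is none. The system has \emph{width} $w$ if every time lies in at most $w$ spans.

Given $(\theta,w)$, put $\sigma=\theta/w$. The \emph{rank} $k_t$ is the number of singular values of $Z_t$ that are at least $\sigma$, and $\Pi_t$ projects onto the corresponding left singular vectors. Then $k_t=0$ only if $Z_t=0$. If $\|\xi\|_\infty\le2$, then
\begin{equation}\label{eq:Z}
\|Z_t\xi\|\le\|\Pi_tR_t\xi\|+\|\Pi_tY_t\xi\|+2\theta .
\end{equation}
In a damped system we also have $\|Z_t\|_F^2\le k_t/c+1$.

\para{The Game.} The variables are played in increasing order. For each $j$, an adaptive adversary announces a \emph{shift} $|m_j|\le1/8$, and the player chooses $x_j\in\{\pm1\}$. The \emph{outcome} is $\xi_j=x_j-m_j$.

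Before the game the player receives a \emph{request} $(P,\Phi,a)$. Here $P\succeq0$ has diagonal entries at most $1$, $\Phi$ is a moderate list of vectors satisfying $\phi\phi\T\preceq I+P$, and $a\in\R^J$. The request is \emph{met with slack $\kappa$} if
\[
|\ip\phi\xi|\le\kappa\ \text{ for all }\phi\in\Phi,\qquad\text{and}\qquad\ip a\xi\le0 .
\]
We use three conventions.
\begin{itemize}
\item \emph{Merging.} A bounded number of pairs $(P,\Phi)$ can be merged by averaging the matrices, at the cost of a constant factor in the slack. A request restricts to any subset of the variables.
\item \emph{Drifts.} If a strategy is fed the shifts $m+b$ and has outcome $\xi^\circ$, the true outcome is $\xi=\xi^\circ+b$. We call $b$ a \emph{drift}. Our basic strategies tolerate shifts up to $1/4$ and all our drifts have entries $o(1)$, so there is always room for them. In particular, it suffices to achieve $\ip a\xi\le\epsilon\|a\|$ with $\epsilon$ negligible, and then add the drift $-\epsilon a/\|a\|$.
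\item \emph{Computed shifts.} We sometimes compute a shift from earlier outcomes, and bound it using the guarantee of the strategy itself. This is not circular. At the first illegal shift, let the adversary announce $0$ from then on. The guarantee holds for this legal play, and it bounds the shift in question.
\end{itemize}

\subsection{Feedback and Dead Columns}

\begin{lemma}[Feedback]\label{lem:fb}
Let $C_t$ and $A_t$ be matrices of norm at most $1$, and let $0<\gamma\le1$. Given inputs $\eta_t$, put $z_0=0$ and
\[
\beta_t=-\gamma A_t\T C_tz_{t-1},\qquad z_t=C_tz_{t-1}+A_t(\eta_t+\beta_t)=\bar C_tz_{t-1}+A_t\eta_t,
\]
where $\bar C_t=(I-\gamma A_tA_t\T)C_t$.
\begin{enumerate}
\item[(i)] The map $L$ from $(\eta_{s+1},\dots,\eta_t)$ to their contribution to $z_t$ satisfies $\gamma LL\T\preceq I-\bar C\bar C\T$, where $\bar C=\bar C_t\cdots\bar C_{s+1}$. In particular $\|L\|\le\gamma^{-1/2}$.
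\item[(ii)] The response $M:\eta\mapsto\beta$ is strictly block lower triangular and $\|M\|\le1$. Each of its block rows and block columns has norm at most $\sqrt\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows by induction from $\gamma A_tA_t\T\preceq I-\bar C_t\bar C_t\T$. It gives the bound on the rows. Next,
\[
\gamma(\|z_t\|^2-\|z_{t-1}\|^2)\le-2\ip{\beta_t}{\eta_t+\beta_t}+\|\eta_t+\beta_t\|^2=\|\eta_t\|^2-\|\beta_t\|^2 .
\]
Summing gives $\|M\|\le1$. If $\eta_s$ is the only nonzero input, summing over $t>s$ gives $\|\beta\|^2\le\gamma\|z_s\|^2\le\gamma\|\eta_s\|^2$.
\end{proof}

\begin{lemma}[Dead columns]\label{lem:dead}
For a system with moderately many variables and any threshold $\theta$, one can compute $P\succeq0$ with diagonal at most $1$ such that $\|Y_t\xi\|^2\lesssim(\theta\ell)^2\,\xi\T P\xi$ for all $t$ and $\xi$.
\end{lemma}
\begin{proof}
For each $j$ that dies, let $y_j$ consist of the blocks $\mathbf 1_{s>p_j}(I-C_s\T C_s)^{1/2}r_{s-1,j}$ for $s\in[T]$, followed by $r_{Tj}$. By telescoping, $\|y_j\|<\theta$. For the same reason, $\|\sum_{j\in B}\xi_jr_{tj}\|\le\|\sum_{j\in B}\xi_jy_j\|$ whenever all $j\in B$ are dead at time $t$.

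Sort these variables by time of death and consider the dyadic intervals $B$ of this order. They have $h=O(\ell)$ different sizes. Define $P$ by $\xi\T P\xi=(h\theta^2)^{-1}\sum_B\|\sum_{j\in B}\xi_jy_j\|^2$. At any time the dead variables form a disjoint union of at most $h$ such intervals. Now apply Cauchy--Schwarz.
\end{proof}

Let $\Pi$ be a projection. To \emph{guard} $\Pi Y_t$ is to merge into the request this $P$ and the suitably scaled rows of $\Pi Y_t$, in an orthonormal basis of the range of $\Pi$. Slack $\kappa$ then gives
\begin{equation}\label{eq:guard}
\|\Pi Y_t\xi\|\lesssim\theta\ell\kappa\sqrt{\operatorname{rank}\Pi}.
\end{equation}
The same $P$ serves for moderately many pairs $(\Pi,t)$ at once.

\subsection{Partitioning into Groups}

Consider a damped system of width $w$ at threshold $\theta$, and put $\omega=\sigma^2/(2w)$. Two distinct variables $j,j'$ are \emph{neighbors} if $|\ip{r_{tj}}{r_{tj'}}|\ge\omega$ for some $t$ lying in both spans.

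\begin{lemma}[Partition]\label{lem:part}
Each variable has at most $\Delta=\lceil20/(c\omega^4)\rceil$ neighbors. In time $T\cdot\mathrm{poly}(d,w,\Delta,\log T)$ one can partition the variables into groups of size $O(w\Delta)$, each with a \emph{level} between $0$ and $\log T$ and an interval of times called its \emph{window}, such that:
\begin{enumerate}
\item[(i)] the window of a group contains the spans of its members, and windows on the same level are disjoint;
\item[(ii)] neighbors lie in the same group or on consecutive levels;
\item[(iii)] if $\|\xi\|_\infty\le2$ and $\|Z_{t,G}\xi\|\lesssim\sqrt{k_{t,G}}$ for every group $G$, then $\|Z_t\xi\|\lesssim\sqrt k$, where $k$ is the number of singular values of $Z_t$ that are at least $\sigma/2$.
\end{enumerate}
Here the rank $k_{t,G}$ is defined with the same $(\theta,w)$.
\end{lemma}
\begin{proof}
\emph{Degree.} Fix $j$. Split the times $t\ge j$ into at most $5/\omega^2$ intervals on which $\|r_{tj}\|^2$ varies by at most $\omega^2/4$. Let $s$ be the end of the interval containing $t$, and let $C=C_s\cdots C_{t+1}$. For $j'\le t$,
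\[
|\ip{r_{tj}}{r_{tj'}}-\ip{r_{sj}}{r_{sj'}}|=|\ip{r_{tj}}{(I-C\T C)r_{tj'}}|\le(\|r_{tj}\|^2-\|r_{sj}\|^2)^{1/2}\le\omega/2 .
\]
So every neighbor $j'$ has $|\ip{r_{sj}}{r_{sj'}}|\ge\omega/2$ at one of the ends $s$. Since $\|R_s\|^2\le1/c$, each end accounts for at most $4/(c\omega^2)$ neighbors. The graph is computed by maintaining the at most $w$ relevant columns.

\emph{Groups.} We recurse, starting on level $0$ with the window $[T]$ and nothing marked. A call receives a window and the unassigned variables whose spans lie in it. At most $4w\Delta$ of these are \emph{marked}.

Choose at most $2\Delta+1$ \emph{cut times}, including the midpoint of the window, so that each remaining interval contains at most $2w\Delta$ neighbors of marked variables. The group of the call consists of the marked variables and the variables whose spans contain a cut. Recurse on each remaining interval, one level down, marking the neighbors of the group.

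A newly marked variable is a neighbor either of a previously marked variable, or of a variable whose span contains one of the two cuts bounding the interval. So again at most $2w\Delta+2w\Delta$ variables are marked. This gives the size bound and (i). The spans of neighbors intersect, so their calls are equal or nested, and the marking rule gives (ii).

\emph{Part (iii).} Consider the alive columns on the levels of one parity. By (ii), their Gram matrix differs from its block diagonal part, with one block per group, by at most $w\omega=\sigma^2/2$ in norm. Weyl's inequality gives $\sum_Gk_{t,G}\le k$ over these groups. Their total contribution has squared norm at most $\sum_G\|Z_{t,G}\xi\|^2+2w\sigma^2$. This is $O(k)$, because $k\ge1$ unless $Z_t=0$. Add the two parities.
\end{proof}

\subsection{Playing the Groups of One Level}\label{sec:seq}

Let $G_1,\dots,G_q$ be sets of moderately many variables, each entirely preceding the next. Let $E_g$ be matrices with a common number of rows, whose columns are indexed by $G_g$ and have norm at most $1$. Put $D_g=(I+E_g\T E_g)^{-1/2}$ and $A_g=E_gD_g$, and fix $0<\gamma\le1$. We play $G_g$ with the drift
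\[
b_g=D_g\beta_g,\qquad\text{where}\quad\beta_g=-\gamma A_g\T z_{g-1},\quad z_g=\sum_{h\le g}E_h\xi_h .
\]
Let $\xi_g^\circ$ be the outcome without the drift, and let $\eta_g=D_g^{-1}\xi_g^\circ$. Then $\xi_g=D_g(\eta_g+\beta_g)$, and $z_g$ follows the recursion of Lemma~\ref{lem:fb} with $C_t=I$. Hence
\begin{equation}\label{eq:norms}
\|\eta\mapsto\xi\|\le2,\qquad\|\eta\mapsto z_g\|\le\gamma^{-1/2},\qquad\|\eta\mapsto b_g\|\le\gamma^{1/2}.
\end{equation}

\begin{lemma}[Sequencing]\label{lem:seq}
Suppose that each $G_g$ can meet any request with slack $\kappa\ge1$. Let $Q\ge2$ vectors $\psi$ of norm at most $1$ be given, moderately many of which are nonzero on each $G_g$. Then the requests can be chosen so that $|\ip\psi{\eta_{\le g}}|\lesssim\kappa\log Q$ for all $\psi$ and $g$.

If the total number of variables is moderate, we can also achieve $\ip{a'}\eta\le\epsilon\|a'\|$ for a given $a'$ and a negligible $\epsilon$. In that case $\log Q$ is replaced by $\log Q+\ell$.
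\end{lemma}
\begin{proof}
Let $W=6Q/(\epsilon\|a'\|)$, or $W=0$ if there is no $a'$. Consider the potential
\[
\Psi_g=\sum_{\psi,\pm}\exp\big(\pm\ip\psi{\eta_{\le g}}/\kappa+\|\psi_{>g}\|^2\big)+W\ip{a'}{\eta_{\le g}},\qquad\Psi_0\le6Q .
\]
The request to $G_g$ has the matrix $E_g\T E_g$ and the vectors $D_g^{-1}\psi_g/\|\psi_g\|$ for $\psi_g\ne0$. It ensures that $u=\pm\ip{\psi_g}{\eta_g}/\kappa$ satisfies $u^2\le s:=\|\psi_g\|^2\le1$. So $e^{u-s}\le e^{-s}(1+u+s)\le1+e^{-s}u$.

Thus $\Psi_g-\Psi_{g-1}$ is at most a linear form in $\xi_g^\circ$ that is known in advance. We take this form as the vector $a$ of the request. Then $\Psi_g\le6Q$ throughout, which proves the first statement and the bound on $\ip{a'}\eta$. If $W>0$, then $\|\eta\|$ is moderate, so each exponential is at most $Q\,2^{O(\ell)}$.
\end{proof}

\section{Two Basic Strategies}\label{sec:basic}

\subsection{Large Rank}

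The uniform distribution on $[-1,1]^N$ is a $1$-Lipschitz image, coordinate by coordinate, of the standard Gaussian. So every $L$-Lipschitz function $f$ satisfies $\mathrm{Var}f\le\E\|\nabla f\|^2$ and $\Pr(f\ge\E f+s)\le e^{-s^2/(2L^2)}$.

\begin{lemma}\label{lem:large}
Consider a system with moderately many times, and arbitrary projections $\Pi_t$ of rank $k_t$. There is a randomized strategy with moderate running time that, with high probability, meets a given request with slack $O(\ell^2)$ and achieves $\|\Pi_tR_t\xi\|\lesssim\sqrt{k_t}+\ell^2$ for all $t$.
\end{lemma}
\begin{proof}
Let $N=|J|$ and $E=P^{1/2}$. We first build a bounded feedback rule for independent noise, and then use two copies of it to play the game.

\para{A Cascade of Feedback Rules.} For $1\le i\le h=\log\ell+O(1)$, put $\delta_i=2^{-i-2}$ and $\gamma_i=2^{-i}\delta_i^2$. Let $M_i$ be the response in Lemma~\ref{lem:fb} with parameter $\gamma_i$, contractions $C_t\oplus I$ and columns $A_j=(v_j,Ee_j)/\sqrt2$. (At times that are not variables, $A_t=0$.) Then $R_t(I+M_i)$ and $E(I+M_i)$ have norm at most $\sqrt{2/\gamma_i}$.

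Let $u$ be uniform in $[-1,1)^J$, and let $\clip_i$ truncate each coordinate to $[-\delta_i,\delta_i]$. Define
\begin{gather*}
o_1=u,\qquad o_{i+1}=\clip_i(M_io_i)-M_io_i,\\
X(u)=u+\sum_{i\le h}\clip_i(M_io_i)=\sum_{i\le h}(I+M_i)o_i+o_{h+1}.
\end{gather*}
Thus $X_j(u)=u_j+f_j(u_{<j})$ with $|f_j|\le1/4$. Each $o_i$ is an odd $1$-Lipschitz function of $u$, and each coordinate of $M_io_i$ is $\sqrt{\gamma_i}$-Lipschitz. So a given coordinate is clipped in layer $i$ with probability at most $p_i=2\exp(-2^{i-1})$.

The Jacobian of $o_{i+1}$ has norm at most $1$, and its rows vanish at the unclipped coordinates. The variance inequality therefore gives $\E\,o_{i+1}o_{i+1}\T\preceq p_iI$. With $p_0=1$, the function $\bar X=\sum_{i\le h}(I+M_i)o_i$ satisfies
\[
\E\|\Pi_tR_t\bar X\|\le\sum_i\sqrt{2k_tp_{i-1}/\gamma_i}\lesssim\sqrt{k_t}.
\]
The functions $\bar X$, $R_t\bar X$ and $E\bar X$ are odd and $O(\ell^{3/2})$-Lipschitz. Each $\phi\in\Phi$ can be written as $\phi_0+Ey$ with $\|\phi_0\|,\|y\|\le1$. Call $u$ \emph{good} if
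\[
o_{h+1}=0,\qquad\|\Pi_tR_tX(u)\|\lesssim\sqrt{k_t}+\ell^2\ \text{ for all }t,\qquad|\ip\phi{X(u)}|\lesssim\ell^2\ \text{ for all }\phi .
\]
With suitable constants, concentration and a union bound show that $u$ is bad with negligible probability.

\para{Two Copies.} The player builds $u$ and $u'$ one coordinate at a time. Given $m_j$, put $s=m_j+f_j(u)-f_j(u')$, so $|s|\le3/4$. After choosing $u_j$, set $x_j=1$ if $u_j+s\ge0$ and $x_j=-1$ otherwise, and put $u_j'=u_j+s-x_j$. Then $\xi=X(u)-X(u')$. Moreover, $u_j\mapsto u_j'$ is a rotation of $[-1,1)$ modulo $2$, so it preserves the uniform distribution.

Assume $\|a\|\le1$, and put
\[
F=\ip a{X(u)-X(u')}+4N\big(\mathbf 1_{u\text{ bad}}+\mathbf 1_{u'\text{ bad}}\big).
\]
Let $F_j$ be the mean of $F$ when the coordinates after $j$ in both copies are uniform. Initially this mean is negligible. Since $F$ is a function of $u$ plus a function of $u'$, the average of $F_j$ over a uniform $u_j$ equals the previous value, whatever $m_j$ is.

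The player samples moderately many candidates for $u_j$, estimates $F_j$ for each from moderately many samples, and takes the best one. We have $|F|=O(N)$ and $\log n\le2^\ell$. So by Hoeffding's inequality, with high probability every step increases the value by a negligible amount. At the end $F$ is at most a negligible quantity. Hence both copies are good, and $\ip a\xi$ is at most a negligible quantity.
\end{proof}

\subsection{Small Systems}

The next strategy has no additive loss, even at times of rank one.

\begin{lemma}\label{lem:small}
Consider a system with $N=\ell^{O(1)}$ variables and moderately many times, of width $w_1$ at threshold $\theta_1$. There is a deterministic strategy, computable in time $2^{\ell^{O(1)}}$, that meets a given request with slack $O(\ell^2)$ and achieves $\|Z_t\xi\|\lesssim\sqrt{k_t}$ for all $t$.
\end{lemma}
\begin{proof}
Guard every $\Pi_tY_t$, and let $P$ denote the merged matrix. By \eqref{eq:Z} and \eqref{eq:guard}, it suffices to meet the request and achieve $\|\Pi_tR_t\xi\|\lesssim\sqrt{k_t}$. We first show that this is possible. The proof uses a large constant $h$ and a small constant $\gamma$. In Steps 1 and 2, hidden constants depend on neither.

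\para{Step 1: Strong Feedback.} Put $J_1=J$. Let $M_i$ be the response in Lemma~\ref{lem:fb} with parameter $\gamma$, where $A_j=v_j$ for $j\in J_i$ and $A_t=0$ otherwise. Put $U_i=I+M_i$, a matrix indexed by $J_i$, and
\[
J_{i+1}=\{j\in J_i:(U_i\T PU_i)_{jj}>4\ell^2\}.
\]
Since $\tr(U_i\T PU_i)\le4|J_i|$, we have $|J_{i+1}|\le|J_i|/\ell^2$. So there are $O(1)$ nonempty \emph{classes} $J_i\setminus J_{i+1}$.

Let $U$ be the matrix whose $j$th column is that of $U_i$ when $j$ is in class $i$. It is unit lower triangular and $\|U\|=O(1)$. The rows and columns of $U-I$ have norm $O(\sqrt\gamma)$, and $U\T PU$ has diagonal at most $4\ell^2$. We substitute $\xi=U\zeta$.

On each class, the columns of $R_tU$ are those of a system with the contractions $\bar C_t$ of Lemma~\ref{lem:fb}. Write its matrices as $\bar R_t=\bar Z_t+\bar Y_t$, at the threshold $\theta_2=\ell^{-10}$. Let $n_t$ be its number of alive variables. We claim that
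\begin{equation}\label{eq:near}
\|(I-\Pi_t)\bar R_te_j\|\le\theta_2^4,\qquad n_t\theta_2^2\le2k_t/\gamma .
\end{equation}
Indeed, $\|(I-\Pi_t)Z_t\|\le\theta_1$, so Lemma~\ref{lem:dead} bounds the first quantity by $O(\theta_1\ell^2)$. The second inequality then follows from $\|\Pi_t\bar R_t\|_F^2\le k_t/\gamma$.

\para{Step 2: A Convex Target.} Put $a'=U\T a$. Call the $h$ variables with the largest $|a_j'|$ \emph{forced} (all of them if $N\le h$). Let $\alpha$ be the maximum of $|a'_j|$ over the others, or $0$ if there are none. Let $\mathcal K$ be the convex set of vectors $\zeta$ supported on the unforced variables that satisfy the following, for all $j\in J$, $\phi\in\Phi$, $t$ and all classes:
\begin{align}
&|\zeta_j|\le K,\qquad|((U-I)\zeta)_j|\le K\sqrt\gamma,\qquad|\ip{a'}\zeta|\le K\alpha,\label{eq:K1}\\
&|\ip\phi{U\zeta}|\le K\ell^2,\qquad\|\Pi_t\bar Y_t\zeta\|\le\sqrt{k_t},\label{eq:K2}\\
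&\|\bar Z_t\zeta\|\le K'\sqrt{k_t}/\gamma .\label{eq:K3}
\end{align}

\begin{claim}\label{clm:win}
There are constants $K,K',\rho$, independent of $h$ and $\gamma$, with the following property. Suppose that for each unforced $j$ in turn, an adversary announces $|u_j|\le1/2$ and the player picks $\zeta_j\in\{u_j\pm1\}$. Then the player can force $\zeta\in\rho\mathcal K$.
\end{claim}

The claim is proved in Appendix~\ref{app}.

\para{Step 3: Playing.} In our game, $\zeta_j=x_j+u_j$ with $u_j=-m_j-((U-I)\zeta)_j$, and $u_j$ is known before $j$ is played. Follow the claim on the unforced variables. On the forced ones choose $x_j$ with $a_j'x_j=-|a_j'|$.

Fix $h=\lceil2\rho K\rceil$, and then fix $\gamma$ so small that $|u_j|\le1/4+\rho K\sqrt\gamma+O(h\sqrt\gamma)\le1/2$. Each forced variable has $a_j'\zeta_j\le-\alpha/2$. Hence $\ip a\xi=\ip{a'}\zeta\le\rho K\alpha-h\alpha/2\le0$.

A forced variable changes $R_t\xi$ by at most $3/2$ in norm, and changes $\ip\phi\xi$ by $O(\ell)$. So \eqref{eq:K2} and \eqref{eq:K3} give slack $O(\ell^2)$ and $\|\Pi_tR_t\xi\|\lesssim\sqrt{k_t}$.

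\para{Step 4: Computing.} Round the shifts to a grid of negligible mesh. The game tree then has $2^{O(\ell N)}$ leaves, and the winning condition is a moderate list of explicit inequalities. Backward induction finds a winning strategy. The rounding changes the outcome negligibly.
\end{proof}

\section{$\ell_2$ to $\ell_2$ Prefix Discrepancy}\label{sec:main}

\subsection{A Strategy for One Group}

\begin{lemma}\label{lem:group}
Consider a damped system with moderately many times, of width $w_0$ at threshold $\theta_0$, and a request. There is a randomized strategy with running time $2^{\ell^{O(1)}}$ that, with high probability,
\begin{enumerate}
\item[(i)] meets the request with slack $O(\ell^{13})$;
\item[(ii)] achieves $|\ip\phi\xi|\lesssim\ell^4$ for those $\phi\in\Phi$ with $\|\phi\|\le1$;
\item[(iii)] achieves $\|Z_t\xi\|\lesssim\sqrt{k_t}$ for all $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
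Primes refer to the threshold $\theta_1$, so $R_t=Z_t'+Y_t'$. Guard all $\Pi_tY_t$ and $\Pi_tY_t'$. Call a time \emph{thin} if at most $\ell^{220}$ variables are $\theta_1$-alive. Let $\mathcal S$ be the set of variables that are $\theta_1$-alive at some thin time, and let $\mathcal L$ be the rest.

We play the two sets separately, each with the restricted request. By \eqref{eq:Z} and \eqref{eq:guard}, it suffices to prove (i), (ii) and $\|\Pi_tR_t\xi\|\lesssim\sqrt{k_t}$ for each set.

\para{The Set $\mathcal L$.} Use Lemma~\ref{lem:large}. At a thin time $R_{t,\mathcal L}=Y'_{t,\mathcal L}$, so \eqref{eq:guard} applies. At any other time, $\ell^{220}\theta_1^2\le\|Z_t\|_F^2\le k_t/c+1$. Thus $k_t\ge\ell^9$, and the additive term $\ell^2$ is absorbed.

\para{The Set $\mathcal S$.} A variable is alive during an interval of times. So a variable of $\mathcal S$ that is $\theta_1$-alive at time $t$ is also $\theta_1$-alive at the nearest thin time on one side of $t$. Hence at most $2\ell^{220}$ of them are alive at once, and $\mathcal S$ has width $w_1$ at threshold $\theta_1$. Lemma~\ref{lem:part} splits $\mathcal S$ into \emph{cells} of size $\ell^{O(1)}$ on $O(\ell)$ levels.

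On each level, play the cells by Lemma~\ref{lem:small}, arranged as in Section~\ref{sec:seq}. Take $\gamma=\ell^{-18}$, and let $E_g$ consist of the columns of $P^{1/2}$ that belong to the cell $g$. Apply Lemma~\ref{lem:seq} to the normalizations of the following linear forms in $\eta$, whose norms are bounded by \eqref{eq:norms}.
\begin{itemize}
\item The forms $\ip\phi\xi$, restricted to the level. Writing $\phi=\phi_0+P^{1/2}y$ with $\|\phi_0\|,\|y\|\le1$, we see that their norms are at most $2+\ell^9$. The norm is at most $2$ if $\|\phi\|\le1$.
\item The coordinates of $b_g$, and the inner products of $b_g$ with the right singular vectors of each $Z'_{t,g}$. Their norms are at most $\ell^{-9}$.
\end{itemize}
Let $a'$ represent the form $\ip a\xi$ on the level, so $\|a'\|\le2\|a\|$.

Each listed form is then at most $O(\ell^3)$ times its norm. Summing over the levels gives (i) and (ii), after a negligible final drift that restores $\ip a\xi\le0$. The drifts $b_g$ have entries $O(\ell^{-6})$, and
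\[
\|Z'_{t,g}b_g\|\lesssim\ell^{-6}\|Z'_{t,g}\|_F\lesssim\sqrt{k'_{t,g}} .
\]
Together with Lemma~\ref{lem:small}, this gives $\|Z'_{t,g}\xi\|\lesssim\sqrt{k'_{t,g}}$ for every cell.

The matrix $Z'_{t,\mathcal S}$ consists of columns of $Z_t$, and $\theta_1/(2w_1)\ge\theta_0/w_0$. So Lemma~\ref{lem:part}(iii) gives $\|Z'_{t,\mathcal S}\xi\|\lesssim\sqrt{k_t}$. Finally, $\|\Pi_tY'_{t,\mathcal S}\xi\|\lesssim\theta_1\ell^{14}\sqrt{k_t}$ by \eqref{eq:guard}.
\end{proof}

\subsection{Algorithm}

Take the system with $J=[n]$, the input vectors, and $C_t=I-cv_tv_t\T$. It is damped by Lemma~\ref{lem:fb}(i). At most $d/(c\theta_0^2)$ variables are $\theta_0$-alive at once, so it has width $w_0$. The algorithm does the following.

\begin{enumerate}
\item Apply Lemma~\ref{lem:part}. This gives groups $G$ of moderate size on at most $2^{\ell+1}$ levels. Let $W_G$ be the window of $G$, and $T_G$ its last time.

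\item For each group, keep only its \emph{critical times}. These are its variables, their times of death, and the times at which $k_{t,G}$ changes. There are moderately many, because singular values of $Z_{t,G}$ cannot increase between the other events.

\item Play each group by Lemma~\ref{lem:group}. Arrange the groups of each level as in Section~\ref{sec:seq}, with $\gamma=2^{-12\ell}$ and $E_G=Y_{T_G,G}/\theta_0$. The requests come from Lemma~\ref{lem:seq}, for the following forms in $\eta$. For each dyadic interval of groups of the level, take $\sqrt\gamma$ times the $d$ coordinates of the contribution of that interval to $z$ at its last group.

\item Merge two more items into the request of $G$. First, guard $Y_{t,G}$ at all critical times. Second, add the vectors $\sqrt c\,R_{t-1,G}\T v_t$, which have norm at most $1$, for all $t$ that belong to $G$ or have a neighbor in $G$.

\item For $t=1,\dots,n$, obtain $x_t$ from the group containing $t$, using the shift
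\[
m_t=-c\sum_{G:\,t\in W_G}\ip{v_t}{R_{t-1,G}\xi}.
\]
\end{enumerate}

\subsection{Analysis}

With probability at least $1-n^{-2}$, all applications of Lemma~\ref{lem:group} succeed. We assume that they do. We have
\begin{equation}\label{eq:decomp}
\sum_{j\le t}x_jv_j=\sum_{G:\,t\in W_G}(Z_{t,G}\xi+Y_{t,G}\xi)+\sum_{G:\,T_G<t}Y_{T_G,G}\xi .
\end{equation}
Indeed, all variables of $G$ are dead at time $T_G$ if $T_G<n$, and so the right-hand side changes by $(m_t+\xi_t)v_t=x_tv_t$ at step $t$.

\para{Finished Groups.} Fix a level. The forms in Step 3 have norm at most $1$ by Lemma~\ref{lem:fb}(i). There are $O(nd)$ of them, and each group meets $O(d\log n)$ of them. So each is $O(\ell^{13}\log n)$ by Lemma~\ref{lem:seq}. Every $z_g$ is a sum of $O(\log n)$ contracted contributions of dyadic intervals. Therefore
\[
\|z_g\|\lesssim\gamma^{-1/2}\sqrt d\,\ell^{13}\log^2n,\qquad\text{so}\quad\|z_g\|\le2^{9\ell}\quad\text{and}\quad\|b_g\|\le\gamma\|z_{g-1}\|\le2^{-3\ell}.
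\]
The last sum in \eqref{eq:decomp} thus has norm at most $2^{\ell+1}\theta_02^{9\ell}=o(1)$.

\para{Current Groups.} The drift changes $Z_{t,G}\xi$ and $Y_{t,G}\xi$ by at most $2^{-3\ell}/\sqrt c$. So Lemma~\ref{lem:group} and \eqref{eq:guard} give
\begin{equation}\label{eq:cur}
\|Z_{t,G}\xi\|\lesssim\sqrt{k_{t,G}},\qquad\|Y_{t,G}\xi\|\le2^{-2\ell}
\end{equation}
at the critical times. Between critical times both vectors only undergo contractions and $k_{t,G}$ is constant. So \eqref{eq:cur} holds at all times.

At most one group on each level has $t\in W_G$, so the terms $Y_{t,G}\xi$ in \eqref{eq:decomp} total $o(1)$. The terms $Z_{t,G}\xi$ add up to $Z_t\xi$, which has norm $O(\sqrt d)$ by Lemma~\ref{lem:part}(iii). Hence every prefix sum has norm $O(\sqrt d)$.

\para{The Shifts Are Legal.} By Lemma~\ref{lem:part}(i) and (ii), at most three groups in the sum defining $m_t$ contain $t$ or a neighbor of $t$. By Step 4 and Lemma~\ref{lem:group}(ii), each contributes $O(\ell^4\sqrt c)=O(1/\ell)$ to $m_t$.

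In the other groups, the dead columns contribute $o(1)$ in total, by \eqref{eq:cur}. A variable $j$ of such a group that is alive at time $t-1$ has $t$ in its span, and it is not a neighbor of $t$. So
\[
|\ip{v_t}{r_{t-1,j}}|\le2|\ip{r_{tt}}{r_{tj}}|<2\omega .
\]
These variables contribute at most $4w_0\omega=o(1)$. Thus $|m_t|=o(1)$.

\para{Running Time.} The partition takes time $n2^{O(\ell)}$. A group costs $2^{\ell^{O(1)}}$, plus $2^{O(\ell)}$ for each time in its window, and each time lies in $O(\log n)$ windows. Lemma~\ref{lem:seq} only updates the forms that meet the current group. The coefficients of these forms are computed by one backward pass over each dyadic interval. The total is $n2^{\ell^{O(1)}}$.

\subsection{Putting Things Together}\label{sec:together}

\begin{fact}[{\cite[Theorem 1]{AA26}}]\label{fact:AA}
Given $v_1,\dots,v_n\in\R^d$ of norm at most $1$, one can sample signs in time $O(nd)$ such that each prefix sum is a sum of three (dependent) standard Gaussian vectors in $\R^d$.
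\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n$ is bounded, any signs will do. If $d>\log n$, use Fact~\ref{fact:AA}. By Gaussian concentration, all prefix sums have norm $O(\sqrt d+\sqrt{\log n})=O(\sqrt d)$ with probability at least $1/2$. If $d\le\log n$, use the algorithm above. In either case, check the output in time $O(nd)$ and repeat on failure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (b) follows by scaling. For (a) we use Chobanyan's transference \cite{Cho94,HS14}. Suppose that the partial sums in the current order have norm at most $H$, and take signs of prefix discrepancy $B=O(\sqrt d)$. List the positive vectors in order, followed by the negative vectors in reverse order. Up to sign, each new partial sum is half the sum or half the difference of an old partial sum and a signed one. So $H$ is replaced by $(H+B)/2$. Start from $H\le n$ and repeat $\lceil\log n\rceil$ times.
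\end{proof}

\section{Concluding Remarks}

Theorem~\ref{thm:main} attains the optimal order of $\ell_2$ prefix discrepancy for every $n$ and $d$. Three questions remain.
\begin{enumerate}
\item[(a)] Can the algorithm be made deterministic? Randomness enters only through Fact~\ref{fact:AA} and the sampling in Lemma~\ref{lem:large}.
\item[(b)] Is time $O(nd)$ possible when $d$ is much smaller than $\log n$?
\item[(c)] What is the best leading constant? Ours is very large, as are the exponents hidden in the running time.
\end{enumerate}

\appendix
\section{Proof of Claim~\ref{clm:win}}\label{app}

For a probability density $f$, let $I_j(f)=\int(\partial_jf)^2/f$ be its Fisher information in coordinate $j$. We construct an even density on $\mathcal K$ with all $I_j$ bounded, and convert it into a strategy.

\subsection{From a Density to a Strategy}

\begin{lemma}\label{lem:KL}
Let $f$ be a probability density on $\R^N$ with bounded support and mean zero. Suppose that $\frac12\int|f(z+6e_j)-f(z)|\,dz\le\frac16$ for all $j$. Then in the game of Claim~\ref{clm:win} the player can force $\zeta\in\conv\{f>0\}$.
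\end{lemma}
\begin{proof}
We allow $f$ to have additional real or binary coordinates, with mean $\bar y$. We prove by induction on $N$ that the player can force $(\zeta,\bar y)\in\conv\{f>0\}$. The case $N=0$ is clear.

Add a binary coordinate by setting
\[
f'(z,0)=\tfrac12\max_\pm f(z\pm3e_N),\qquad f'(z,1)=\tfrac12\min_\pm f(z\pm3e_N).
\]
The old coordinates keep their means, and the new bit has mean $\beta\ge5/12$. Sorting a pair of numbers does not increase $\ell_1$ distances, so $f'$ satisfies the hypothesis for $j<N$. By induction, with coordinate $N$ now counted as additional, the first $N-1$ moves can achieve $(\zeta_{<N},0,\bar y,\beta)\in\conv\{f'>0\}$.

In such a convex combination, a point with bit $0$ can be moved into $\{f>0\}$ by at least one of $\pm3e_N$, and a point with bit $1$ by both. So the set of $s$ with $(\zeta_{<N},s,\bar y)\in\conv\{f>0\}$ contains an interval $[s_0-3\beta,s_0+3\beta]$ with $|s_0|\le3(1-\beta)$. This interval has length at least $2$ and meets $[-\frac12,\frac12]$. It therefore contains $u_N-1$ or $u_N+1$.
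\end{proof}

\subsection{The Cost of a Constraint}

We use Royen's theorem \cite{Roy14}: for a centered Gaussian measure $\mu$ and origin-symmetric convex sets $A,B$, we have $\mu(A\cap B)\ge\mu(A)\mu(B)$.

\begin{lemma}\label{lem:bar}
Let $\mu$ be the centered Gaussian measure with covariance $\Gamma^{-1}$. Consider finitely many constraints $\|V_i\zeta\|\le\tau_i$, with $p_i:=\mu(\|V_i\zeta\|>\tau_i/2)\le1/2$. There is an even $C^2$ density $f$, vanishing wherever a constraint fails, such that
\[
I_j(f)\le\Gamma_{jj}+O(1)\sum_ip_i\|V_ie_j\|^2/\tau_i^2\qquad\text{for all }j.
\]
\end{lemma}
\begin{proof}
Let $\chi(s)=(1-(2s-1)_+^3)_+^4$ for $s\ge0$. This function is $C^2$, nonincreasing and log-concave. It equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Put $\chi_i(\zeta)=\chi(\|V_i\zeta\|/\tau_i)$ and $f\propto\mu\prod_i\chi_i$. Since $\int\partial_j^2f=0$,
\[
I_j(f)=\int f\,\partial_j^2(-\log f)=\Gamma_{jj}+\sum_i\int f\,\partial_j^2(-\log\chi_i).
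\]
Differentiation gives $\chi_i\,\partial_j^2(-\log\chi_i)\lesssim\mathbf 1_{\|V_i\zeta\|>\tau_i/2}\|V_ie_j\|^2/\tau_i^2$.

Let $\nu_i\propto\mu\prod_{i'\ne i}\chi_{i'}$ be a probability measure. The product has symmetric convex superlevel sets, so Royen's theorem gives $\nu_i(\|V_i\zeta\|\le\tau_i/2)\ge1-p_i$. Hence the $i$th term is at most $O(1)\frac{p_i}{1-p_i}\|V_ie_j\|^2/\tau_i^2$.
\end{proof}

\subsection{Spectral Scales}

We return to the setting of Lemma~\ref{lem:small}. Fix a class and a set $J'$ of its variables, with weights $q_j\in[q_*,q_*/\theta_2]$. Put $D=\mathrm{diag}(q)$ and $H_t=\sqrt\gamma\,\bar Z_{t,J'}$, so that $\|H_t\|\le1$.

\begin{lemma}\label{lem:scales}
There are finitely many constraints $\|V\zeta\|\le\tau$, with $\tau\ge4\|V\|_F$ and
\[
\sum\|V\|_F^4\,\|VD^{1/2}\|_F^2/\tau^6\lesssim\sum_{j\in J'}q_j,
\]
which together with $\|\zeta\|_\infty\le K$ (for $K\ge1$) imply $\|H_t\zeta\|\lesssim K\sqrt{k_t/\gamma}$ for all $t$.
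\end{lemma}
\begin{proof}
Let $\lambda_0=\theta_2q_*$, and let $\lambda$ range over the numbers $2^r\lambda_0\le q_*/\theta_2$ with integer $r\ge0$. For each $\lambda$, put
\[
B_t=H_tD/\lambda,\qquad Q_t=(I+B_t\T B_t)^{-1},\qquad L_t=Q_tB_t\T,\qquad X_t=L_tH_t,
\]
with $H_0=0$. Note that $X_tD/\lambda=I-Q_t$. Define
\[
\|V\|_\lambda^2=\|V\|_F^2+\|VD^{1/2}\|_F^2/\lambda\ \le\ 2\|V\|_F^2+\|VD/\lambda\|_F^2 .
\]

\para{Step 1: Variation.} Each variable has at most two \emph{events}, its arrival and its death. Give each event of $j$ the weight $\min(1,q_j^2/\lambda^2)+\theta_2^2$. Let $e(s,t)$ be the total weight of the events in $(s,t]$.

Fix $s<t$ and put $C=\bar C_t\cdots\bar C_{s+1}$. Let $B'=CB_s$, and define $Q'$ and $L'$ from $B'$ as above. Write $H_t=CH_s+H^+-H^-$, where $H^+$ holds the new alive columns, and $H^-$ holds the columns of $CH_s$ that have died. Then
\[
X_t-X_s=(L_t-L')H_t+(L'C-L_s)H_s+L'H^+-L'H^- .
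\]
The last term has squared Frobenius norm at most $e(s,t)$, since dead columns have norm less than $\theta_2$.

For the two middle terms, Lemma~\ref{lem:fb}(i) gives $H^+(H^+)\T\preceq I-CC\T$. We have $L_sL_s\T=Q_s-Q_s^2$, $L'L'^{\top}=Q'-Q'^2$ and $L'CL_s\T=(I-Q')Q_s$. Expanding,
\[
\|L'C-L_s\|_F^2+\|L'(I-CC\T)^{1/2}\|_F^2+\|Q'-Q_s\|_F^2=\tr(Q'-Q_s).
\]

For the first term, $B_t$ and $B'$ differ only in columns that have an event in $(s,t]$, and column $j$ has norm at most $q_j/\lambda$. The matrices $-iQ$ and $L$ are blocks of the resolvent $(\mathcal B+iI)^{-1}$ of $\mathcal B=\left(\begin{smallmatrix}0&B\T\\B&0\end{smallmatrix}\right)$, and this resolvent has norm at most $1$. Changing the columns with $q_j\le\lambda$ changes the resolvent, in Frobenius norm, by no more than it changes $\mathcal B$. Changing $r$ other columns changes it by a matrix of rank at most $2r$ and norm at most $2$. Hence
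\[
\|L_t-L'\|_F^2+\|Q_t-Q'\|_F^2\lesssim e(s,t).
\]
Moreover, adding column $j$ lowers $\tr Q$ by at most $\min(1,q_j^2/\lambda^2)$, and deleting a column raises it. So $\tr(Q'-Q_t)\le e(s,t)$.

Altogether, $\|X_t-X_s\|_\lambda^2\lesssim\tr(Q_t-Q_s)+2e(s,t)$. Let $\Omega_t$ be a suitable constant multiple of $\tr(Q_t-I)+2e(0,t)$. Then $\Omega_0=0$ and
\begin{equation}\label{eq:var}
\|X_t-X_s\|_\lambda^2\le\Omega_t-\Omega_s,\qquad\sum_\lambda\lambda\,\Omega_T\lesssim\sum_{j\in J'}q_j .
\end{equation}
The second inequality uses $Q_T\preceq I$, $\sum_\lambda\lambda\min(1,q_j^2/\lambda^2)\lesssim q_j$ and $\sum_\lambda\lambda\theta_2^2\lesssim q_*$.

\para{Step 2: Chaining.} For $i\ge0$, let $t^{(i)}$ be the first time $s\ge0$ with $\lfloor4^i\Omega_s\rfloor=\lfloor4^i\Omega_t\rfloor$. Then $\|X_t-X_{t^{(i)}}\|_\lambda\le2^{-i}$. The set $\mathcal T_i$ of nonzero values of $t^{(i)}$ has size at most $4^i\Omega_T$. Impose the following constraints, omitting zero matrices:
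\begin{itemize}
\item $\|(X_s-X_{s^{(i)}})\zeta\|\le8\cdot2^{-i/2}$ for $s\in\mathcal T_{i+1}$;
\item $\|X_s\zeta\|\le8\cdot2^{-i/2}$ for $s\in\mathcal T_i$ with $\|X_s\|_\lambda\le2^{1-i}$;
\item $\|X_s\zeta\|\le8\|X_s\|_\lambda$ for $s\in\mathcal T_0$.
\end{itemize}
There are finitely many. A constraint with index $i$ adds at most $\lambda\|V\|_\lambda^6/\tau^6\lesssim\lambda8^{-i}$ to the sum in the lemma. So that sum is $O(\sum_\lambda\lambda\Omega_T)$, as required by \eqref{eq:var}.

Put $\mu_\lambda=\|X_t\|_\lambda$. If $\mu_\lambda\ge1$, chain from $t^{(0)}$ to $t$. If $2^{-i-1}\le\mu_\lambda<2^{-i}$, chain from $t^{(i)}$ to $t$. In both cases,
\begin{equation}\label{eq:chain}
\|X_t\zeta\|^2\lesssim\mu_\lambda^2+\mu_\lambda .
\end{equation}

\para{Step 3: Summing over Scales.} Let $\nu_1\ge\nu_2\ge\cdots$ be the singular values of $H_tD$, with left singular vectors $y_i$. All are at most $q_*/\theta_2$. Put $s_i=\nu_i^2/\lambda^2$. Then
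\[
\|X_t\zeta\|^2=\sum_i\frac{s_i}{(1+s_i)^2}\ip{y_i}{H_t\zeta}^2 .
\]
By Cauchy--Schwarz, $y_i\T H_tDH_t\T y_i\le\nu_i$. Hence
\[
\mu_\lambda^2\le\sum_i\frac{s_i(1+\sqrt{s_i})}{(1+s_i)^2}\le2\sum_i\min(s_i,s_i^{-1/2}).
\]
It follows that $\mu_\lambda^2+\mu_\lambda\lesssim\sum_i\min(s_i^{1/2},s_i^{-1/4})$. Summing over $\lambda\ge\lambda_0$ gives
\[
\sum_\lambda(\mu_\lambda^2+\mu_\lambda)\lesssim\sum_i\min(1,\nu_i/\lambda_0)\le k_t+\sum_{i>k_t}\nu_i/\lambda_0 .
\]
The sum $\sum_{i>k_t}\nu_i$ is at most the nuclear norm of $(I-\Pi_t)H_tD$. By \eqref{eq:near}, this is at most $n_t\theta_2^4q_*/\theta_2\le2\lambda_0k_t/\gamma$.

Each $\nu_i\ge\lambda_0$ has $s_i\in[1,4)$ for some $\lambda$. So by \eqref{eq:chain}, the component of $H_t\zeta$ along these $y_i$ has squared norm $O(k_t/\gamma)$. For the remaining component, write $H_t\zeta=(H_tD)(D^{-1}\zeta)$ and note that only alive coordinates matter. That component has norm at most $\lambda_0K\sqrt{n_t}/q_*\le K\sqrt{2k_t/\gamma}$.
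\end{proof}

\subsection{Completing the Proof}

We work on the unforced coordinates. Let $\bar P$ be the sum over the classes of the matrices given by Lemma~\ref{lem:dead} for $\bar Y_t$. Put
\[
\Gamma=I+\ell^{-2}U\T PU+\bar P+a'a'^{\top}/\alpha^2,
\]
omitting the last term and the corresponding constraint if $\alpha=0$. The diagonal of $\Gamma$ is $O(1)$. We apply Lemma~\ref{lem:bar} to three families of constraints.

\para{The Constraints \eqref{eq:K1}.} After division by $1$, $\sqrt\gamma$ and $\alpha$ respectively, these linear forms have variance $O(1)$. Together they form a matrix whose columns have norm $O(1)$. For a large constant $K$, they add $O(1)$ to each $I_j$.

\para{The Constraints \eqref{eq:K2}.} We have $\ip\phi{U\zeta}^2\lesssim\ell^2\,\zeta\T\Gamma\zeta$. Each of the $k_t$ rows of $\Pi_t\bar Y_t$ gives a linear form whose square is at most $O((\theta_2\ell)^2)\,\zeta\T\Gamma\zeta$, and we constrain it to be at most $1$ in absolute value. All these constraints lie at $\Omega(\ell)$ standard deviations, and there are moderately many. They add $2^{O(\ell)}e^{-\Omega(\ell^2)}=o(1)$ to each $I_j$.

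\para{The Constraints \eqref{eq:K3}.} Fix weights $q_j\ge0$, not all zero. Adding their average to each weight doubles their sum and makes the ratio of any two at most $N+1$. So each class splits into $O(1)$ sets to which Lemma~\ref{lem:scales} applies. Together with \eqref{eq:K1}, the resulting constraints imply \eqref{eq:K3} for a constant $K'$.

Since $\Gamma^{-1}\preceq I$, Markov's inequality for the fourth moment gives $p\le48\|V\|_F^4/\tau^4\le1/2$ for each of them. So they add $O(\sum_jq_j)$ to $\sum_jq_jI_j$.

\medskip
We have shown that for every $q\ge0$, some even density on $\mathcal K$ has $\sum_jq_jI_j\le K_0\sum_jq_j$, where $K_0$ is independent of $h$ and $\gamma$. The set $\mathcal K$ does not depend on $q$, and each $I_j$ is convex under mixtures. By the separating hyperplane theorem, a single even density on $\mathcal K$ has $I_j\le2K_0$ for all $j$.

Dilate this density by $\rho=18\sqrt{2K_0}$. The resulting density $f$ on $\rho\mathcal K$ satisfies
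\[
\tfrac12\int|f(z+6e_j)-f(z)|\,dz\le3\int|\partial_jf|\le3\sqrt{I_j(f)}\le\tfrac16 .
\]
Lemma~\ref{lem:KL} now proves Claim~\ref{clm:win}. \qed

\begin{thebibliography}{GFL26}
\bibitem[AA26]{AA26} I.~Aden-Ali. Optimal online discrepancy minimization in linear time. arXiv:2607.04388, 2026.
\bibitem[ALS21]{ALS21} R.~Alweiss, Y.~P. Liu and M.~Sawhney. Discrepancy minimization via a self-balancing walk. \emph{STOC}, 2021.
\bibitem[Ban12]{Ban12} W.~Banaszczyk. On series of signed vectors and their rearrangements. \emph{Random Structures \& Algorithms} 40, 2012.
\bibitem[BG17]{BG17} N.~Bansal and S.~Garg. Algorithmic discrepancy beyond partial coloring. \emph{STOC}, 2017.
\bibitem[BG81]{BG81} I.~B\'ar\'any and V.~S. Grinberg. On some combinatorial questions in finite-dimensional spaces. \emph{Linear Algebra Appl.} 41, 1981.
\bibitem[Cho94]{Cho94} S.~Chobanyan. Convergence a.s.\ of rearranged random series in Banach space and associated inequalities. \emph{Probability in Banach Spaces 9}, 1994.
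\bibitem[DJJ26]{DJJ26} K.~Dutta, A.~V. Jha and H.~Jiang. Near-optimal constructive bounds for $\ell_2$ prefix discrepancy and Steinitz problems via affine spectral independence. arXiv:2604.13355, 2026.
\bibitem[DO95]{DO95} G.~Ding and B.~Oporowski. Some results on tree decomposition of graphs. \emph{J. Graph Theory} 20, 1995.
\bibitem[GFL26]{GFL26} S.~Guo, E.~X. Fang and J.~Lu. Vector balancing in polynomial time. arXiv:2609.23540, 2026.
\bibitem[HS14]{HS14} N.~Harvey and S.~Samadi. Near-optimal herding. \emph{COLT}, 2014.
\bibitem[KL26]{KL26} S.~R. Karingula and S.~Lovett. An elementary proof of the Koml\'os conjecture. arXiv:2609.20979, 2026.
\bibitem[OAI26]{OAI26} OpenAI. The Euclidean Steinitz--Bergstr\"om theorem. Preprint, github.com/openai/math, September 2026.
\bibitem[Roy14]{Roy14} T.~Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. \emph{Far East J. Theor. Stat.} 48, 2014.
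\bibitem[Ste13]{Ste13} E.~Steinitz. Bedingt konvergente Reihen und konvexe Systeme. \emph{J. Reine Angew. Math.} 143, 1913.
\bibitem[Woo09]{Woo09} D.~R. Wood. On tree-partition-width. \emph{European J. Combin.} 30, 2009.
\end{thebibliography}

\end{document}
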